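\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}

\title[Global existence]{Global existence for energy critical waves
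in domains of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The defocusing energy critical wave equation, with Neumann or Dirichlet
boundary conditions, is shown to be globally well posed in the energy space
on every smooth compact domain of dimension $n\ge3$. The space-time norms of
the solution are bounded by an explicit function of the energy. The main
ingredient is a new sharp $L^q$ estimate for spectral projectors, valid for
some $q<2n/(n-2)$ without any assumption on the curvature of the boundary.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a smooth compact Riemannian manifold with boundary, of
dimension $n\ge3$, for instance the closure of a smooth bounded domain in
$\R^n$. Let $\Delta$ be its Laplacian, with either Neumann or Dirichlet
boundary conditions. Set $2^*=\frac{2n}{n-2}$, $a=\frac4{n-2}$ and
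$f(u)=|u|^au$. We study real solutions of
\begin{equation}\label{NLW}
\begin{gathered}
(\partial_t^2-\Delta)u+f(u)=0\quad\text{in }\R\times\Omega,\qquad
(u,\partial_tu)_{|t=0}=(u_0,u_1),\\
\partial_nu_{|\R\times\partial\Omega}=0\qquad\text{or}\qquad
u_{|\R\times\partial\Omega}=0 .
\end{gathered}
\end{equation}
The associated energy is
\[
E(u)=\int_\Omega e(u)\,dx,\qquad
e(u)=\frac{|\partial_tu|^2+|\nabla u|^2}2+\frac{|u|^{2^*}}{2^*}.
\]
For $n=3$, global existence was proved by Burq, Lebeau and Planchon
\cite{BLP} in the Dirichlet case and by Burq and Planchon \cite{BP} in the
Neumann case. Blair, Smith and Sogge \cite{BSS} then obtained it for
\emph{small} data when $n=4$, and noted that large data were beyond the
reach of their Strichartz estimates. For $n\ge5$ those estimates do not give
local existence, and we know of no result on general domains.

Let $H^1_B$ be $H^1(\Omega)$ in the Neumann case and $H^1_0(\Omega)$ in the
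Dirichlet case, and let $\cH=H^1_B\times L^2$. We use the space
$S(I)=L^{q_2}(\Omega;L^{p_2}(I))$, in which the time integration comes
first. Its exponents $2^*<q_2\le p_2<\infty$ depend only on $n$ and are
fixed in Section~2. We prove the following.

\begin{thm}\label{th1}
Let $n\ge3$. For every $(u_0,u_1)\in\cH$, problem \eqref{NLW} has a unique
global solution in
\[
X=C^0(\R;H^1_B)\cap C^1(\R;L^2(\Omega))\cap S_{\rm loc}(\R).
\]
The energy is conserved, and the flow is continuous on $\cH$, locally
uniformly in time. There is $C=C(\Omega)$ such that, on every interval $I$
of length at most $1$,
\begin{equation}\label{unif}
\|u\|_{S(I)}+\|u\|_{L^{\frac{2(n+1)}{n-2}}(I\times\Omega)}
\le\exp\bigl(C(1+E(u))^C\bigr).
\end{equation}
\end{thm}

\begin{rem}\label{rem3}
For $n=3$ these are the solutions of \cite{BLP,BP}, and \eqref{unif} also
holds for their norm $L^5_tL^{10}_x$; see the end of Section~3. Those papers
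give no bound in terms of the energy, which is a known obstacle in the
theory of attractors \cite{KSZ}. In $\R^n$, global existence goes back to
\cite{St,Gr,ShSt}, and uniform bounds to \cite{BG,Na}. The bound \eqref{unif}
has the same form as that of Tao \cite{Tao} in $\R^3$. Uniform bounds outside
certain obstacles in $\R^3$, with Dirichlet conditions, are obtained in
\cite{LL}.
\end{rem}

\begin{rem}
Stronger linear estimates than those of \cite{BSS} are known when the
boundary is strictly concave \cite{SS95} or strictly convex \cite{ILLP,IS}.
Here the second fundamental form is arbitrary: it may change sign and vanish
to any order. We do not address uniqueness without the condition
$u\in S_{\rm loc}$.
\end{rem}

We write $A\lesssim B$ for $A\le CB$ with a harmless constant $C$, and
$\la s\ra=(1+s^2)^{1/2}$.

\section{Local existence}

Let $A=\sqrt{-\Delta}$ and $\Pi_\lambda=1_{[\lambda,\lambda+1)}(A)$. As in
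\cite{BLP,BP}, the local theory starts from an estimate on $\Pi_\lambda$.
The one we need is new for $n\ge4$, and is proved in the Appendix.

\begin{thm}\label{th2}
There is $q_n\in(2,2^*)$, depending only on $n$, such that for
$q_n\le q\le\infty$
\begin{equation}\label{cluster}
\|\Pi_\lambda v\|_{L^q(\Omega)}\lesssim\la\lambda\ra^{\sigma(q)}
\|v\|_{L^2(\Omega)},\qquad \sigma(q)=\frac{n-1}2-\frac nq .
\end{equation}
\end{thm}

\begin{rem}
Smith and Sogge \cite{SS07} proved \eqref{cluster} for $q\ge5$ if $n=3$, and
for $q\ge4$ if $n\ge4$. They proposed $q\ge\frac{6n+4}{3n-4}$ as the optimal
range. We do not reach that range: our $q_n$ is only slightly smaller than
$2^*$. This is all that Theorem~\ref{th1} requires.
\end{rem}

Call $(q,p)$ \emph{admissible} if $q_n\le q<\infty$ and $2<p<\infty$, and set
$\gamma(q,p)=\frac n2-\frac nq-\frac1p$. Fix an admissible pair $(q_1,p_1)$
with $\gamma(q_1,p_1)=\frac12$ and $q_1<2^*$. Define $(q_2,p_2)$ by
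\[
\frac a{q_2}=1-\frac2{q_1},\qquad\frac a{p_2}=1-\frac2{p_1}.
\]
Then $\gamma(q_2,p_2)=1$. Taking $q_1$ close to $2^*$, we have
$2^*<q_2\le p_2$ and $p_1\le p_2$. On an interval $I$ with $|I|\le1$, put
$Z=L^{q_1}_xL^{p_1}_t$ and $Z'=L^{q_1'}_xL^{p_1'}_t$. (Norms in this order
were used for waves in $\R^3$ in \cite{BeGo}.) Then $S\subset Z$, and
H\"older's inequality gives
\begin{equation}\label{holder}
\||u|^av\|_{Z'}\le\|u\|_S^a\|v\|_Z .
\end{equation}

For dyadic $\lambda\ge1$ let $P_{\le\lambda}=\psi_0(A/\lambda)$, where
$\psi_0\in C_c^\infty$ is even and equals $1$ on $[-1,1]$. Let
$P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$ and $P_1=P_{\le1}$. For even
$\psi\in C_c^\infty$, the kernel $K$ of $\psi(A/\lambda)$ satisfies the
classical bounds
\begin{equation}\label{kernel}
|K(x,y)|+\lambda^{-1}|\nabla_xK(x,y)|\lesssim_k
\lambda^n\la\lambda d(x,y)\ra^{-k}.
\end{equation}
They follow from finite speed of propagation, after a dyadic decomposition
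of $\hat\psi$, and from the $L^2\to L^\infty$ bounds which elliptic
regularity gives for $(1+A^2/\lambda^2)^{-k}$ and its gradient. In particular
$\psi(A/\lambda)$, $\lambda^{-1}\nabla\psi(A/\lambda)$ and their adjoints are
uniformly bounded on every $L^q_xL^p_t$.

\begin{prop}\label{strich}
Let $(\partial_t^2-\Delta)u=F$ on $I$, with $|I|\le1$ and $t_0\in I$. Let
$Y=L^q_xL^p_t$ with $(q,p)$ admissible and $\gamma=\gamma(q,p)$, or let
$Y=L^\infty_tL^2_x$ and $\gamma=0$. Then
\begin{equation}\label{half}
\|\la A\ra^{\frac12-\gamma}u\|_Y+\|\la A\ra^{-\frac12-\gamma}\partial_tu\|_Y
\lesssim\|\la A\ra^{\frac12}u(t_0)\|_2
+\|\la A\ra^{-\frac12}\partial_tu(t_0)\|_2+\|F\|_{Z'}.
\end{equation}
Consequently, with $c_\lambda=\lambda\|P_\lambda u(t_0)\|_2
+\|P_\lambda\partial_tu(t_0)\|_2+\lambda^{1/2}\|P_\lambda F\|_{Z'}$,
\begin{equation}\label{dyadic}
\lambda\|P_\lambda u\|_Y+\|\nabla_{t,x}P_\lambda u\|_Y
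\lesssim\lambda^\gamma c_\lambda .
\end{equation}
\end{prop}

\begin{proof}
The kernel of $A$ contributes only an ordinary differential equation, and we
disregard it. Let $\chi\in C_c^\infty$ equal $1$ on $I$, and let
$s=\frac12-\frac1p$. Sobolev's inequality in $t$, Plancherel's and
Minkowski's inequalities, and \eqref{cluster} give
\[
\|e^{\pm itA}v\|_{L^q_xL^p_t}^2\lesssim
\int\la\tau\ra^{2s}\|\hat\chi(\tau\mp A)v\|_q^2\,d\tau
\lesssim\|\la A\ra^{s+\sigma(q)}v\|_2^2 .
\]
Since $s+\sigma(q)=\gamma$, this proves \eqref{half} for $F=0$. By duality
it also bounds the Duhamel term when the integral is taken over all of $I$,
and this settles the case $Y=L^\infty_tL^2_x$.

In the other cases we use the argument of Christ and Kiselev \cite{CK}. The
function $J\mapsto\|F\|_{Z'(J)}^2$ is continuous and superadditive, as
$p_1',q_1'\le2$. The function $J\mapsto\|v\|_{Y(J)}^\rho$ is subadditive for
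$\rho=\min(p,q)>2$. Bisect $I$ repeatedly so that
$\|F\|_{Z'(J)}^2\le2^{-k}\|F\|^2_{Z'(I)}$ on the intervals of generation $k$.
The retarded integral is the sum over $k$ of the actions of left halves on
the corresponding right halves. Generation $k$ contributes
$O(2^{k/\rho-k/2})\|F\|_{Z'}$, which is summable. Finally, \eqref{dyadic}
follows from \eqref{half} and \eqref{kernel}.
\end{proof}

We next sum over frequencies. Let $(q,p)$ be admissible, with
$\gamma(q,p)=1$ and $q>q_n$. Take $1/q_\pm=1/q\pm\eps$ with $\eps$ small, and
set
\[
d_\lambda=\max_\pm\lambda^{1-\gamma(q_\pm,p)}
\|P_\lambda u\|_{L^{q_\pm}_xL^p_t}.
\]
Apply $(L^{q_-},L^{q_+})_{\frac12,q}=L^q$ to the series
$\sum_\lambda\|P_\lambda u\|_{L^p_t}$. This gives
\begin{equation}\label{sum}
\|u\|_{L^q_xL^p_t}\lesssim\|d\|_{\ell^q}
\lesssim\|c\|_{\ell^2}^{2/q}\|d\|_{\ell^\infty}^{1-2/q}
\lesssim\|c\|_{\ell^2}.
\end{equation}
Use \eqref{dyadic} with the pairs $(q_\pm,2p)$, and then with
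$((1-\vartheta)q_\pm,(1-\vartheta)p)$ for a small $\vartheta>0$. By
H\"older's inequality,
\begin{equation}\label{refined}
d_\lambda\lesssim(\lambda|I|)^{\frac1{2p}}c_\lambda,\qquad
d_\lambda\lesssim c_\lambda^{1-\vartheta}
\bigl(\lambda^{-\frac{n-2}2}\|P_\lambda u\|_{L^\infty(I\times\Omega)}
\bigr)^\vartheta .
\end{equation}

\begin{lem}\label{chain}
Let $\|u\|_B^2=\sum_\lambda\lambda\|P_\lambda u\|_Z^2$. Then
$\sum_\lambda\lambda\|P_\lambda f(u)\|_{Z'}^2\lesssim
\|u\|_S^{2a}\|u\|_B^2$.
\end{lem}

\begin{proof}
For $\lambda\ge2$ write $P_\lambda=\lambda^{-2}\psi(A/\lambda)A^2$. Then
$P_\lambda v=\lambda^{-2}(\nabla\psi(A/\lambda))^*\nabla v$ for
$v\in H^1_B$. Apply this to $v=f(P_{\le\lambda}u)$, and estimate $f(u)-v$
directly. By \eqref{holder} and \eqref{kernel},
\[
\|P_\lambda f(u)\|_{Z'}\lesssim\|u\|_S^a
\sum_\mu\min(1,\mu/\lambda)\|P_\mu u\|_Z .
\]
This also holds for $\lambda=1$. Schur's test concludes the proof.
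\end{proof}

\begin{cor}\label{local}
Problem \eqref{NLW} has a unique maximal solution in
$C^0H^1_B\cap C^1L^2\cap S_{\rm loc}$. On every compact interval of length at
most $1$, the sequence $c$ associated with $F=-f(u)$ lies in $\ell^2$. There
is $\eta_0>0$ such that
\begin{equation}\label{small}
\|u\|_{S(I)}\le\eta_0\quad\Longrightarrow\quad
\|c\|_{\ell^2}\lesssim\|(u,\partial_tu)(t_0)\|_{\cH}.
\end{equation}
If the maximal time $T^*$ is finite, then $\|u\|_{S([0,T^*))}=\infty$.
\end{cor}

\begin{proof}
By \eqref{dyadic}, \eqref{sum} and dominated convergence, the $B\cap S$ norm
of the linear solution tends to $0$ with $|I|$. By Lemma~\ref{chain}, the
Duhamel map therefore preserves a small ball of $B\cap S$. This ball is
complete for the norm of $Z$, and \eqref{half} and \eqref{holder} show that
the map is a contraction for that norm. The fixed point has $c\in\ell^2$,
hence is continuous with values in $\cH$.

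The same two estimates, on intervals where the $S$ norms are small, give
uniqueness. So near each time a solution coincides with the one just
constructed, and $c\in\ell^2$ on compact intervals. We then have
\[
\|c\|_{\ell^2}\lesssim\|(u,\partial_tu)(t_0)\|_\cH
+\|u\|_S^a\|c\|_{\ell^2},
\]
which gives \eqref{small}. If $\|u\|_{S([0,T^*))}$ were finite, \eqref{small}
would apply up to $T^*$ on a final subinterval. Then $(u,\partial_tu)$ would
have a limit in $\cH$ at $T^*$, and could be continued.
\end{proof}

\section{Global existence}

We first outline the argument. A large $S$ norm produces many bubbles of
potential energy, as in \cite{Bo,Na,Tao}. Only a few of them can be
spacelike separated, so many lie in one cone, at very different scales. This
is ruled out by the dilation identity, used as in \cite{ShSt,BS}. We take a
dilation field tangent to $\partial\Omega$. No boundary term then appears,
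and the trace estimates of \cite{BLP,BP} are not needed.

\subsection{The $L^{2^*}$ estimate}
Let $u$ be a solution on a compact interval $I$ with $|I|\le1$. The function
$v=P_{\le\lambda}u$ is smooth in $x$, satisfies the boundary condition, and
tends to $u$ in the energy norm, uniformly on $I$. It solves
\[
(\partial_t^2-\Delta)v+f(v)=G_\lambda,\qquad
G_\lambda=f(v)-P_{\le\lambda}f(u).
\]
By \eqref{holder} and \eqref{dyadic},
\[
\|G_\lambda\|_{Z'}\lesssim_u\sum_{\mu>\lambda}\mu^{-1/2}c_\mu
=o(\lambda^{-1/2}),\qquad
\|v\|_Z+\|\nabla_{t,x}v\|_Z\lesssim_u\lambda^{1/2}.
\]
So the integral of $G_\lambda$ against a bounded multiple of $v$ or of
$\nabla_{t,x}v$ tends to $0$. This justifies all the integrations by parts
below. In particular the energy $E=E(u)$ is conserved.

\subsubsection{The flux inequality}
\begin{lem}\label{flux}
Let $B_j\subset\Omega$ be finitely many disjoint closed sets, and let
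$t_j\in I$ satisfy $|t_i-t_j|\le d(B_i,B_j)$. Then
$\sum_j\int_{B_j}e(u)(t_j)\le E$.
\end{lem}

\begin{proof}
There is a $1$-Lipschitz function $\phi:\Omega\to I$ equal to $t_j$ on $B_j$.
Integrate $\partial_te(v)=\operatorname{div}(\partial_tv\nabla v)
+G_\lambda\partial_tv$ between a time slice and the graph of $\phi$:
\[
\int_\Omega\bigl(e(v)+\partial_tv\,\nabla v\cdot\nabla\phi\bigr)
(\phi(x),x)\,dx=E+o(1).
\]
The integrand is nonnegative, and equals $e(v)(t_j)$ almost everywhere on
$B_j$.
\end{proof}

Applied to a ball and the complement of a concentric ball, the lemma gives
\begin{equation}\label{cone}
\int_{B(x_*,R)}e(u)(t)\le\int_{B(x_*,R+|t-t'|)}e(u)(t').
\end{equation}
Hence, if $0\in I$, the function $\mathbf e(t)=\int_{B(x_*,2t)}e(u)(t)$ is
nondecreasing for $t>0$.

\subsubsection{Non concentration}
\begin{prop}\label{noconc}
Let $\eps>0$ be small and $T>0$. Assume that
\begin{equation}\label{good}
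[0,T/\eps]\subset I,\qquad d(x_*,\partial\Omega)\notin[\eps T,4T],\qquad
\mathbf e(T/\eps)-\mathbf e(\eps T)\le\eps .
\end{equation}
Then $\int_{B(x_*,T/\eps)}|u(T)|^{2^*}\lesssim\eps^{1/3}(1+E)$.
\end{prop}

\begin{proof}
Note that $T\le\eps$. By \eqref{cone},
\begin{equation}\label{annulus}
\int_{t+\eps T\le d(x,x_*)\le T/\eps}e(u)(t)\le\eps
\qquad\text{for }\eps T\le t\le T .
\end{equation}
If $d(x_*,\partial\Omega)>4T$, use normal coordinates at $x_*$. Otherwise use
boundary normal coordinates, centered and orthonormal at the boundary point
nearest to $x_*$. On $B(x_*,3T)$ the field $Y=\sum x_i\partial_i$ is tangent
to $\partial\Omega$, and
\[
\nabla Y=\mathrm{Id}+O(T),\qquad|Y|\le d(x,x_*)+C\eps T .
\]
Let $0\le\chi\le1$ be supported in $B(x_*,3T)$ and equal to $1$ on
$B(x_*,2T)$, with $|\nabla\chi|\lesssim1/T$. Set
\[
Du=Yu+\tfrac{n-1}2u,\qquad
\mathcal M(t)=\int_\Omega\chi\,\bigl(t\,e(u)+\partial_tu\,Du\bigr)\,dx .
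\]
The boundary terms in $\mathcal M'$ contain one of the factors $Y\cdot n$ or
$\partial_nu\,(t\partial_tu+Du)$. Both vanish, for either boundary condition.
The terms containing $\nabla\chi$ are $O(\eps^{1/2})$, by \eqref{annulus} and
H\"older's inequality. Therefore
\[
\mathcal M'(t)=-\frac1n\int\chi|u|^{2^*}+O(TE+\eps^{1/2}),
\qquad\eps T\le t\le T .
\]
Splitting the integral at $d(x,x_*)=2\eps T$ and using \eqref{annulus}, we
get $\mathcal M(\eps T)\lesssim T\eps^{1/2}(1+E)$. So
$\mathcal M(T)\lesssim T\eps^{1/2}(1+E)$.

At time $T$, integrate by parts the cross term $\frac{n-1}2\chi Y(u^2)$ in
$\chi(Du)^2$. As $\frac{n-1}2\operatorname{div}Y\ge\frac{(n-1)^2}4$, we find,
using \eqref{annulus} again,
\[
\int\chi(Du)^2\le\int\chi|Y|^2|\nabla u|^2+C\int_{\supp\nabla\chi}u^2
\le T^2\int\chi|\nabla u|^2+CT^2\eps^{1/3}(1+E).
\]
Since $|\partial_tu\,Du|\le\frac T2(\partial_tu)^2+\frac1{2T}(Du)^2$, it
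follows that
\[
\mathcal M(T)\ge\frac T{2^*}\int\chi|u(T)|^{2^*}-CT\eps^{1/3}(1+E).
\]
This proves the bound on $B(x_*,2T)$, and \eqref{annulus} covers the rest of
the ball.
\end{proof}

\subsection{Global existence}
Let $u$ and $I$ be as above and put $\Lambda=2+E$. The constants $C$ depend
only on $\Omega$. Cut $I$ into intervals $I_1,\dots,I_J$ on which the $S$
norm equals $\eta_0$, and a last one on which it is at most $\eta_0$. We
shall prove that
\begin{equation}\label{J}
J\le\exp(\Lambda^C).
\end{equation}

\subsubsection{Bubbles}
On $I_j$ we have $\|c\|_{\ell^2}\lesssim\Lambda^{1/2}$ by \eqref{small}. So
\eqref{sum} and \eqref{refined} provide $\lambda_j$ and
$(t_j,x_j)\in I_j\times\Omega$ with
\[
\lambda_j|I_j|\ge\Lambda^{-C},\qquad
|P_{\lambda_j}u(t_j,x_j)|\ge\Lambda^{-C}\lambda_j^{\frac{n-2}2}.
\]
As $|\partial_tP_\lambda u|\lesssim\lambda^{n/2}E^{1/2}$, we may move $t_j$ so
that its distance to $\partial I_j$ is at least $\Lambda^{-C}/\lambda_j$. By
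\eqref{kernel} and H\"older's inequality, there are closed balls
$B_j=\overline B(x_j,R_j)$ with $R_j=\Lambda^C/\lambda_j$, and numbers
$\eta=\Lambda^{-C}$ and $K=\Lambda^C$, such that
\begin{equation}\label{bubble}
\frac1{2^*}\int_{B_j}|u(t_j)|^{2^*}\ge\eta,\qquad
R_j\le K|t_i-t_j|\quad\text{for all }i\ne j .
\end{equation}

\subsubsection{Counting the bubbles}
Say that $i$ and $j$ are linked if $d(x_i,x_j)\le(2K+1)|t_i-t_j|$. By
Lemma~\ref{flux}, a set of pairwise unlinked indices has at most $E/\eta$
elements. Let $k$ be the largest size of a pairwise linked set. Ramsey's
theorem gives $J\le(k+1)^{E/\eta+1}$.

Take the times of a linked set of size $k$. Repeatedly keep only those lying
in the most populated quarter of their convex hull, until a single time
$t_*$ remains; let $x_*$ be the center of its bubble. Each step divides the
diameter by at least $4$. Before each step, some time is at a distance from
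$t_*$ at least half the diameter. We thus obtain $m\gtrsim\log k$ bubbles on
the same side of $t_*$, at distances $T_1,\dots,T_m$ from it, with
$T_{l+1}\le T_l/2$. By translating and reversing time we may assume that
$t_*=0$ and that these bubbles sit at the times $T_l$. The ball of the $l$-th
one is contained in $B(x_*,(3K+2)T_l)$.

Choose $\eps=\Lambda^{-C}$ so small that $1/\eps\ge3K+2$ and that the
conclusion of Proposition~\ref{noconc} contradicts \eqref{bubble}. Then every
$T_l$ violates one of the conditions \eqref{good}. The first two fail for
$O(\log\frac1\eps)$ values of $l$. Since $\mathbf e$ is monotone and bounded
by $E$, the third fails for $O(E\eps^{-1}\log\frac1\eps)$ values. Thus
$m\le\Lambda^C$, and \eqref{J} follows.

\subsubsection{End of the proof of Theorem~\ref{th1}}
By \eqref{J} and Corollary~\ref{local}, the solution is global. Applying
\eqref{small} and \eqref{sum} on each of the $J+1$ intervals gives
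\eqref{unif}.

Let a sequence of data converge in $\cH$. Since $q_2\le p_2$, the bound
\eqref{unif} lets us cut a compact interval into a bounded number of pieces
on which two given solutions both have small $S$ norm. By \eqref{half} and
\eqref{holder}, the solutions converge locally uniformly in time for the norm
$\|\la A\ra^{1/2}u\|_2+\|\la A\ra^{-1/2}\partial_tu\|_2$. Along any
convergent sequence of times they therefore converge weakly in $\cH$. Their
energies converge as well, so the convergence is strong. \qed

\smallskip
We finally justify Remark~\ref{rem3}. If $n=3$ and $u\in L^5_tL^{10}_x$, then
$f(u)\in L^1_tL^2_x$. So $u\in S$, by Duhamel's formula and the case $F=0$ of
\eqref{sum}. Conversely, \eqref{cluster} holds for $q=5$ by \cite{SS07}, so
\eqref{dyadic} holds for $Y=L^5_{t,x}$. The embedding
$\|v\|_{10}^5\lesssim\sum\lambda^{3/2}\|P_\lambda v\|_5^5$ then gives
$\|u\|_{L^5_tL^{10}_x}\lesssim\|c\|_{\ell^2}$.

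\appendix
\section{Proof of Theorem~\ref{th2}}

The notation here is independent of Sections 2 and 3. Put $d=n-2$,
$q_c=\frac{2(n+1)}{n-1}$, and
\[
\alpha=\frac12-\frac1q,\qquad\sigma=\sigma(q)=n\alpha-\frac12,\qquad
g=(n+1)\alpha-1 .
\]
By \eqref{kernel} it suffices to treat $\frac12(q_c+2^*)\le q\le2^*$, with
$q$ close to $2^*$. In this range $g$ is bounded below by a positive
constant.

As in \cite{SS07,BSS}, localizing to an angle $\varphi$ gains a factor
$\varphi^g$. We use this gain in an induction on scales, which removes the
glancing points one order of contact (in the sense of \cite{MS}) at a time.
At gliding points we also need dispersion in the $d$ tangential directions,
through many reflections. It is derived from quantities which the reflected
flow almost conserves. Besides the semiclassical calculus \cite{Zw}, we use
two results.

\begin{thmA}[Koch--Tataru--Zworski \cite{KTZ}]
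Let $p$ be a real symbol on $T^*\R^n$. Suppose that, on a neighborhood of a
compact set, $\partial_\xi p\ne0$ on $\{p=0\}$ and the hypersurfaces
$\{\xi:p(x,\xi)=0\}$ have nondegenerate second fundamental form. If $v$ is
microlocalized in this compact set and $q\ge q_c$, then
$\|v\|_q\lesssim h^{-\sigma(q)}(\|v\|_2+h^{-1}\|p(x,hD)v\|_2)$.
\end{thmA}

\begin{thmB}[Bourgain--Demeter \cite{BD}]
Consider a compact smooth hypersurface of $\R^{n-1}$ with definite second
fundamental form. Let the functions $v_\nu$ have Fourier supports in
boundedly overlapping caps of width $O(\varphi)$ of its
$O(\varphi^2)$-neighborhood. For $2\le q\le2^*$ and $\eps>0$,
$\|\sum v_\nu\|_q\lesssim_\eps\varphi^{-\eps}(\sum\|v_\nu\|_q^2)^{1/2}$.
\end{thmB}

In both, the constants are uniform for bounded families of data satisfying
the hypotheses uniformly.

\subsection{Setting}
We work on $\{x\ge0\}\times\R^{n-1}_y$, with $y=(t,z)\in\R\times\R^d$ and
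dual variables $\xi$ and $\eta=(\tau,\zeta)$. Thus $t$ is now a space
variable. We write $\|\cdot\|$ for the $L^2$ norm and
$\Op(b)=b(x,y,hD_y)$. If $b$ is compactly supported and each derivative costs
a factor $s^{-1}\le h^{-1/4}$, then $\Op(b)$ is bounded on $L^2$, and
successive terms of the calculus gain $hs^{-2}$. If $s=1$, it is also bounded
on $L^q$. Sobolev's inequality reads
\begin{equation}\label{sob}
\|v\|_q\lesssim h^{-\sigma-1/2}\|v\|_{H^1_h},\qquad
\|v\|_{H^1_h}=\|v\|+\|h\nabla v\|.
\end{equation}

For $k\le6$ let $D_k=\{0\le x\le k/20,\ |(y,\eta)|\le k/20\}$. Let $\chi_k$
be a product of cutoffs in $x$ and in $(y,\eta)$, equal to $1$ near $D_k$ and
supported in $D_{k+1}$. Let $\chi\ge0$ be an even cutoff on $\R$, equal to
$1$ on $[-1,1]$ and supported in $(-2,2)$. We consider real symbols
$r(x,y,\eta)$ on $D_6$ such that, for all vectors $V=(V_\tau,V_\zeta)$,
\begin{equation}\label{H}
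\partial_\tau r\le-c,\qquad\partial_\eta^2r[V,V]\le-c|V_\zeta|^2 .
\end{equation}
To such an $r$ we associate
\[
p=\xi^2-r,\quad R=\re\Op(\chi_5r),\quad P=(hD_x)^2-R,\quad
\|u\|_P=\|u\|+h^{-1}\|Pu\|.
\]
The operator $P$ is self-adjoint with the chosen boundary condition, and $u$
always denotes an element of its domain. Cutoffs which are independent of
$x$ near $x=0$ preserve this domain. We put $r_0=r_{|x=0}$, and call
$\cG=\{x=r_0=0\}$ the glancing set.

\begin{lem}\label{nonglancing}
Let $r$ and $b$ range over bounded sets of symbols, with $r$ satisfying
\eqref{H} and $b$ supported in $D_4$ at a fixed distance from $\cG$. For
$q_c\le q\le2^*$ we have $\|\Op(b)u\|_q\lesssim h^{-\sigma}\|u\|_P$.
\end{lem}

\begin{proof}
Let $\|u\|_P=1$. We may replace $u$ by $v=\Op(b')u$, where $b'$ is a cutoff
to a small neighborhood of one point. If $r<0$ there, the identity
$\la Pv,v\ra=\|hD_xv\|^2-\la Rv,v\ra$ gives $\|v\|_{H^1_h}\lesssim h$, and
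\eqref{sob} applies. If $x>0$ there, large values of $\xi$ are elliptic in
the same way. Theorem~A handles the others, since $\{\xi^2=r\}$ is strictly
convex by \eqref{H}.

There remains the case $x=0$, $r>0$. Let $E$ be a self-adjoint elliptic
tangential operator with symbol $\sqrt r$ near the point. Then
$v_\pm=(hD_x\pm E)v$ satisfies $\|(hD_x\mp E)v_\pm\|\lesssim h$, so its trace
on $x=0$ is bounded in $L^2_y$. Continue $v_\pm$ to small $x<0$ by solving
the homogeneous equation, and cut off. The Hessian of $\sqrt r$ in $\eta$ is
negative definite, so Theorem~A applies to $\xi\mp\sqrt r$. Finally
$v=(2E)^{-1}(v_+-v_-)$.
\end{proof}

Let $u=\Pi_\lambda u$ and $h=1/\lambda$, so that
$\|(h^2\Delta+1)u\|\lesssim h\|u\|$. In boundary normal coordinates the
symbol of $-h^2\Delta-1$ is $\xi^2-(1-|\eta|^2_{x,y})$, where
$|\eta|_{x,y}$ is the norm given by the metric. The proof of
Lemma~\ref{nonglancing} disposes of the interior, of large $\eta$, and of all
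non glancing points. Near a glancing point, choose the coordinates so that
the point is $y=0$, $\eta=(1,0)$, with the metric Euclidean there. Multiply
the metric by a large constant and conjugate by $e^{it/h}$. We obtain the
symbol $r^0=1-|\eta+(1,0)|^2_{x,y}$, which satisfies \eqref{H}. It remains to
prove, for $r=r^0$, that
\begin{equation}\label{goal}
\|\Op(\chi_1)u\|_q\lesssim h^{-\sigma}\|u\|_P .
\end{equation}

\subsection{Rescaling and decoupling}
Fix an integer $N$ with $Ng>1$. On functions of $(y,\eta)$ let
$d/dt=(\partial_\tau r_0)^{-1}\{r_0,\cdot\}$, and set
\[
\kappa_i=(d/dt)^i\,\partial_xr_{|x=0},\qquad i\ge0 .
\]
Let $\rho\in\cG$, and let $(s,z(s),\tau(s),\zeta(s))$ be the integral curve
of $d/dt$ which passes through $\rho$ at $s=t_\rho$. Given a length $L\le1$
and an angle $\varphi\le1$, define, with $s=t_\rho+Lt$,
\[
\Lambda(x,t,z,\tau,\zeta)=\bigl(L\varphi x,\ s,\ z(s)+L\varphi z,\
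\tau(s)+L\varphi\,\dot\zeta(s)\cdot z-\varphi\,\dot z(s)\cdot\zeta
+\varphi^2\tau,\ \zeta(s)+\varphi\zeta\bigr),
\]
and $r^\Lambda=\varphi^{-2}r\circ\Lambda$. We call $\Lambda$
\emph{admissible} if $\Lambda(D_6)\subset D_6$ and
\begin{equation}\label{adm}
\varphi\ge L^N,\qquad|\kappa_i(\rho)|\le\varphi L^{-1-i}\quad(0\le i<N).
\end{equation}
Let $\cF$ consist of $r^0$ and all its admissible rescalings. This family has
three properties.

\emph{It satisfies \eqref{H} uniformly.} Indeed both inequalities are
invariant under rescaling.

\emph{It is bounded in $C^\infty(D_6)$.} In the Taylor expansion of
$r\circ\Lambda$ about the curve, the terms linear in $z$ and $\zeta$ cancel,
because $\dot z=r_\zeta/r_\tau$ and $\dot\zeta=-r_z/r_\tau$. So
$r^\Lambda=(L/\varphi)\,x\,\kappa_0(t_\rho+Lt)+O_{C^\infty}(1)$, where
$\kappa_0$ is evaluated on the curve. By \eqref{adm}, the $t$-derivatives of
$(L/\varphi)\kappa_0(t_\rho+Lt)$ of order less than $N$ are bounded at $t=0$,
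and the others are bounded everywhere.

\emph{It is stable under admissible rescalings.} The map $\Lambda$ sends
integral curves to integral curves. Substitution shows that
$\Lambda\circ\Lambda'$ is the map associated with the image curve and the
parameters $LL'$, $\varphi\varphi'$. The last condition in \eqref{adm} says
only that the $\kappa_i$ of the rescaled symbol are at most $1$ in absolute
value at the origin.

Fix $c_1>0$ small enough. Then, for $r\in\cF$, $\rho\in\cG\cap D_3$ and small
$\varphi$, the choice $L=c_1\varphi$ is always admissible.

Let $\cS(h)\ge1$ be the least constant such that
$\|\Op(\chi_1)u\|_q\le\cS(h)h'^{-\sigma}\|u\|_P$ for all $r\in\cF$ and all
values $h'\in[h,1]$ of the semiclassical parameter. By \eqref{sob},
$\cS(h)\lesssim h^{-1/2}$. \emph{Our aim is to show that $\cS$ is bounded.}
Applying the definition to $\Op(\chi_2)u$ gives, for bounded symbols $b$
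supported in $D_1$,
\begin{equation}\label{loc}
\|\Op(b)u\|_q\lesssim\cS(h)h^{-\sigma}
\bigl(\|\Op(\chi_3)u\|+h^{-1}\|\Op(\chi_3)Pu\|\bigr)+O(h^\infty)\|u\|_P .
\end{equation}

From now on $L$ and $\varphi$ are small, $\rho\in D_3$, and
$L\varphi^2\ge h^{\eps_0}$ with $\eps_0=\eps_0(n)$ small. Put
$\tilde h=h/(L\varphi^2)$ and, for $\dot\Theta=\tau(s)+\zeta(s)\cdot\dot z(s)$,
\[
Uu(x,t,z)=e^{-i(\Theta(s)+L\varphi\zeta(s)\cdot z)/h}\,
u(L\varphi x,s,z(s)+L\varphi z).
\]
The operator $U$ is composed of a change of variables and a multiplication by
a phase, both taken from bounded smooth families, and of an exact dilation.
It preserves the boundary condition. Microlocally on $D_5$ it conjugates $P$
to $\varphi^2\tilde P+O(h)$, where $\tilde P$ is associated with $r^\Lambda$
and $\tilde h$, and the error is pseudodifferential. Note that
$h/\varphi^2=L\tilde h$. It conjugates $\Op(b)$ to an
$\tilde h$-pseudodifferential operator with symbol
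$b\circ\Lambda+O(h^{1/2})$ and the same microsupport, whenever $b\circ\Lambda$
is a bounded symbol. The Jacobian of the dilation is $L^n\varphi^{n-1}$, and
\[
\tilde h^{-\sigma}(L^n\varphi^{n-1})^{-\alpha}=h^{-\sigma}L^{-1/2}\varphi^g .
\]
Let $\Lambda$ be admissible, let $b\circ\Lambda$ be bounded and supported in
$D_1$, and put $\chi^\Lambda=\chi_4\circ\Lambda^{-1}$. Then \eqref{loc} for
$r^\Lambda$ yields
\begin{equation}\label{box}
\|\Op(b)u\|_q\lesssim\cS(h)h^{-\sigma}\varphi^g
\bigl(L^{-1/2}\|\Op(\chi^\Lambda)u\|+h^{-1}\|\Op(\chi^\Lambda)Pu\|\bigr)
+O(h^\infty)\|u\|_P .
\end{equation}

We now cover $\cG$ by such boxes. Take a partition of unity in $t$ at scale
$cL$, with centers $t_k$. For each $k$, let $(z^k,\zeta^k)$ be the first
integrals of $d/dt$ which equal $(z,\zeta)$ at $t=t_k$. Take a partition of
unity at scale $cL\varphi$ in $z^k$ and $c\varphi$ in $\zeta^k$. Multiply the
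products of these functions by $\chi(x/cL\varphi)\chi(r_0/c\varphi^2)$. We
call the resulting symbols $b_\nu$ \emph{cells}. Their sum is $1$ where
$x\le cL\varphi$ and $|r_0|\le c\varphi^2$. Each has a center
$\rho_\nu\in\cG$, and hence a map $\Lambda_\nu$. If $c$ is small, the symbols
$b_\nu\circ\Lambda_\nu$ are bounded and supported in $D_1$. The sets
$\Lambda_\nu(D_5)$ have bounded overlap.

\begin{prop}\label{cells}
If $b$ is a sum of cells $b_\nu$ whose maps $\Lambda_\nu$ are admissible,
then
\[
\|\Op(b)u\|_q\lesssim\cS(h)h^{-\sigma}\varphi^{g/2}
\Bigl(L^{-1}\sum_\nu\|\Op(\chi^{\Lambda_\nu})u\|^2+\|u\|_P^2\Bigr)^{1/2}.
\]
\end{prop}

\begin{proof}
Fix $x$, and localize $y$ smoothly to a ball of radius $L\varphi^2$ centered
at $y_0$. Modulo $O(h^\infty)$, the localized function $\Op(b_\nu)u$ has its
semiclassical frequencies in a cap of width $O(\varphi)$ of the
$O(\varphi^2)$-neighborhood of $\{r_0(y_0,\cdot)=0\}$. This hypersurface is
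strictly convex by \eqref{H}. A ball and a cap determine $\nu$ up to
boundedly many choices. Apply Theorem~B, sum over the balls, and integrate in
$x$. By Minkowski's inequality,
\[
\|\Op(b)u\|_q\lesssim\varphi^{-g/2}
\Bigl(\sum_\nu\|\Op(b_\nu)u\|_q^2\Bigr)^{1/2}+O(h^\infty)\|u\|_P .
\]
Now use \eqref{box}. By the bounded overlap,
$\sum_\nu\|\Op(\chi^{\Lambda_\nu})Pu\|^2\lesssim\|Pu\|^2$.
\end{proof}

\subsection{The compactness argument}
Suppose that $\cS$ is unbounded. Then there are $h=h_j\to0$, $r_j\in\cF$ and
$u_j$ such that
\[
\|u_j\|_{P}=1,\qquad\cS(h_j)\to\infty,\qquad
\|\Op(\chi_1)u_j\|_q\ge\tfrac12\cS(h_j)h_j^{-\sigma}.
\]
After extraction, $r_j\to r$ in $C^\infty$, and there is a finite measure
$\mu\ge0$ with $\la\Op(b)u_j,u_j\ra\to\int b\,d\mu$. Set
\[
\ell(b)=\limsup_j\ \cS(h_j)^{-1}h_j^{\sigma}\,\|\Op(b)u_j\|_q .
\]
Call a point of the interior of $D_3$ (relative to $x\ge0$) \emph{regular} if
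$\ell(b)=0$ for some $b$ equal to $1$ near that point. Let $\Sigma$ be the
relatively closed set of the other points. By a partition of unity,
$\ell(b)=0$ whenever $\supp b$ avoids $\Sigma$, and the same holds for bounded
sequences of symbols supported in a fixed compact set disjoint from $\Sigma$.
We shall prove that $\Sigma$ is empty, which contradicts
$\ell(\chi_1)\ge\frac12$.

Lemma~\ref{nonglancing} gives $\Sigma\subset\cG$. Suppose that
$\Sigma\cap\supp b$ lies in a compact set $K\subset\cG$. Fix $L$ and
$\varphi$, and consider the cells of $r_j$ which meet the
$L\varphi^2$-neighborhood of $K$. Their sum is $1$ near $K$. If they are
admissible for large $j$, and if the corresponding sets $\Lambda_\nu(D_5)$
lie in a closed set $K'$, Proposition~\ref{cells} gives
\begin{equation}\label{crit}
\ell(b)\le C_b\,\varphi^{g/2}\bigl(1+L^{-1}\mu(K')\bigr)^{1/2},
\end{equation}
where $C_b$ does not depend on $L$ and $\varphi$.

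Let $\cG_k=\cG\cap\{\kappa_0=\dots=\kappa_{k-1}=0\}$. In \S\ref{diff} and
\S\ref{glid} we show that $\Sigma\subset\cG_1$. Let us first conclude from
this.

Suppose that $\Sigma\subset\cG_k$ with $1\le k\le N$. Take
$K=\cG_k\cap\supp b$ and $\varphi=L^k$. The centers of the cells are within
$O(L^k)$ of an integral curve issued from $K$ and followed for a time $O(L)$.
So $\kappa_i(\rho_\nu)=O(L^{k-i})$ for $i<k$, and $\kappa_i(\rho_\nu)=O(1)$
for $i\ge k$. Thus \eqref{adm} holds if $L$ is small and $j$ is large. If
$k=N$, then \eqref{crit} gives $\ell(b)\lesssim L^{(Ng-1)/2}\to0$, and
$\Sigma$ is empty.

If $k<N$, let $b$ be supported near a point of $\cG_k$ where $\kappa_k\ne0$.
There $\{r,\kappa_{k-1}\}=\kappa_k\partial_\tau r_0+O(x)$ does not vanish.
For symbols $e$ independent of $x$ near $x=0$, computing
$h^{-1}\la[P,\Op(e)]u_j,u_j\ra$ in the limit gives
\[
\Bigl|\int\{r,e\}\,d\mu\Bigr|\lesssim\sup|e|+\sup|\partial_xe|.
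\]
Take $e=b'^2\arctan(\kappa_{k-1}/L)$, where $b'$ is a fixed cutoff equal to
$1$ near $\supp b$. We get $\mu(\{|\kappa_{k-1}|\le CL,\ b'=1\})\lesssim L$.
So \eqref{crit} gives $\ell(b)\lesssim L^{kg/2}\to0$, and
$\Sigma\subset\cG_{k+1}$. By induction, $\Sigma$ is empty.

\subsection{Diffractive points}\label{diff}
Consider a point of $\cG$ with $\kappa_0>0$, so that $\partial_xr\ge c$
nearby. We claim that, in a small neighborhood of this point,
\begin{equation}\label{smoothing}
\mu(\{x\le\eps,\ |r_0|\le\eps\})\lesssim\eps^{1/2}.
\end{equation}
Then \eqref{crit}, with $L=c_1\varphi$ and $\eps=C\varphi^2$, shows that the
point is regular. (The fact that diffractive points carry no mass is
classical; compare \cite{GL}.)

Over $x>0$, $\mu$ is the projection of the usual semiclassical measure
$\tilde\mu$. The latter is carried by $\{\xi^2=r\}$, and satisfies
$|\int\{p,e\}\,d\tilde\mu|\lesssim\sup|e|$ for $e$ supported in $x>0$. Take
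$e=b'^2\beta(x)\arctan(\xi/\eps^{1/2})$, with $b'$ a fixed cutoff and
$0\le\beta\le1$ nondecreasing and zero near $0$. In $\{p,e\}$, the terms in
which $\beta$ or the arctangent is differentiated are nonnegative, and the
others are bounded. Letting $\beta$ increase to $1_{x>0}$, we obtain, locally,
\begin{equation}\label{interior}
\mu(\{x>0,\ r\le C\eps\})\lesssim\eps^{1/2}.
\end{equation}

Now let $v=\Op(b'(y,\eta)\chi(r_0/\eps))u_j$, viewed as a function of $x$
with values in $L^2_y$. Here $\eps$ is fixed and $j\to\infty$; implicit
constants are independent of $\eps$. Since $\{r,r_0\}=O(x)$, we have
$\|Pv\|_{L^2(x\le3\eps)}\lesssim h$. Pair $Pv$ with $v$ times a cutoff in
$x$. As $|r|\lesssim\eps$ on the supports, we get, using \eqref{interior} for
the second bound,
\begin{equation}\label{vprime}
\int_0^{2\eps}\|hv'\|^2\lesssim\eps+o(1),\qquad
\int_\eps^{2\eps}\|hv'\|^2\lesssim\eps^{3/2}+o(1).
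\end{equation}
For real $\beta(x)$ with $\beta(0)=0$, and for both boundary conditions,
integration by parts gives
\[
\int\Bigl(2\beta'\|hv'\|^2+\beta\la(\partial_xR)v,v\ra
+h^2\beta''\re\la v',v\ra\Bigr)dx=\re\la Pv,2\beta v'+\beta'v\ra .
\]
Take $\beta=\chi(x/\eps)\beta_0$, with $\beta_0=x/(x+Kh^{2/3})$ and $K$ a
large constant. By \eqref{vprime}, the right side is $O(\eps^{1/2})+o(1)$,
and the integral over $[\eps,2\eps]$ is at least $-O(\eps^{1/2})-o(1)$. Also
$h^2\beta_0''^2/\beta_0'\le4K^{-3}$. With G\aa rding's inequality we deduce
\[
\int_0^\eps\bigl(\beta_0'\|hv'\|^2+\beta_0\|v\|^2\bigr)\lesssim
\eps^{1/2}+o(1)+K^{-3}\int_0^\eps\|v\|^2 .
\]
We have $\beta_0\gtrsim K^{-1}$ for $x\ge h^{2/3}$, and
$\beta_0'\gtrsim K^{-1}h^{-2/3}$ for $x\le2h^{2/3}$. By Poincar\'e's
inequality on $[0,2h^{2/3}]$, the left side is
$\gtrsim K^{-1}\int_0^\eps\|v\|^2$. For large $K$ the last term is absorbed,
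and \eqref{smoothing} follows.

\subsection{Gliding points}\label{glid}
Consider finally a point of $\cG$ with $\kappa_0<0$. Let $V$ be a small
neighborhood of it in the variables $(y,\eta)$, on which
$\partial_xr\le-c$ for small $x$. We drop the index $j$; all estimates are
uniform in it.

Let $M$ be a large integer, to be chosen depending only on $n$. Let $\theta$
be dyadic with $h^{1/(2M)}\le\theta\le\theta_0$, where $\theta_0$ is small,
and put
\[
\delta=\theta^M\ge h^{1/2}.
\]
Exponents $C$ in expressions such as $\theta^{-C}$ depend only on $n$, and
not on $M$. Thus $\delta\theta^{-C}$ is as small a power of $\theta$ as we
wish.

\subsubsection{Reduction to a kernel bound}
A \emph{$\theta$-cutoff} is a symbol
$e(y,\eta)\beta(r_0/\theta^2)\chi(x/K\theta^2)$ with values in $[0,1]$. Here
$e\in C_c^\infty(V)$, $\beta\in C_c^\infty(\R)$, and $K$ is so large that
$r\le-\theta^2$ at the points of $\supp(e\beta)$ with $x\ge K\theta^2$ and
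$x$ small. We write $b\prec b'$ if each factor of $b'$ equals $1$ near the
support of the corresponding factor of $b$. In that case
\begin{equation}\label{quasi}
\|\Op(b)u\|_P\lesssim\|u\|+\|Pu\|+h^{-1}\|\Op(b')Pu\|.
\end{equation}
Indeed $\{r,b\}=O(1)$, because $\{r,r_0\}=O(x)$. The commutator with
$(hD_x)^2$ is supported where $r\le-\theta^2$. In that region, the identity
for $\la Pv,v\ra$ used in Lemma~\ref{nonglancing} bounds the microlocal
$H^1_h$ norm of $u$ by $h\theta^{-C}$ times the right side of \eqref{quasi}.

Let $b=e(y,\eta)\chi(x/x_0)$ be a cutoff to a small neighborhood of our
point. Decompose $\chi(r_0/\theta_0^2)$ dyadically and cut each piece in $x$.
This writes $b$ as the sum of three parts: a symbol supported away from
$\cG$; pieces supported in $r\le-\theta^2$; and $\theta$-cutoffs $a_\theta$.
By the elliptic bound just used and \eqref{sob}, the second part contributes
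$O(h^{-\sigma})$. On $\supp a_\theta$ we have $|r_0|\sim\theta^2$, except for
the smallest $\theta$. It now suffices to prove that, for some $c>0$,
\begin{equation}\label{piece}
\|\Op(a_\theta)u\|_q\lesssim\theta^c\,\cS(h)h^{-\sigma}\|u\|_P .
\end{equation}
Indeed this gives $\ell(b)\lesssim\theta_0^c$ for every small $\theta_0$.

Choose $\theta$-cutoffs $a_\theta\prec b_1\prec b_2\prec b_3$, and introduce
an absorbing potential:
\[
w=1-b_3,\qquad W=\re\Op(w),\qquad Q=P-i(h+W^2),\qquad
T_0=\Op(a_\theta)\,hQ^{-1}.
\]
We have $\|hQ^{-1}\|\le1$, and $W\Op(b_2)$ and $\Op(b_2)W$ are $O(h^\infty)$.
By \eqref{quasi}, $f=h^{-1}Q\Op(b_1)u$ satisfies $\|f\|\lesssim\|u\|_P$, and
$\Op(a_\theta)u=T_0f+O(h^\infty)$. So we have to bound $T_0:L^2\to L^q$.
Conversely, for every $f\in L^2$, \eqref{quasi} gives
\begin{equation}\label{Tquasi}
\|T_0f\|_P+\|\Op(b_1)hQ^{-1}f\|_P\lesssim\|f\|.
\end{equation}
The next lemma is a positive commutator estimate in the style of \cite{Mo}.

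\begin{lem}\label{mourre}
Let $h/\delta\le l\le1$, $t_0\in\R$ and $\omega=l^{-1/2}\la(t-t_0)/l\ra^{-1}$.
For $\tilde Q=Q$ or $Q^*$,
\[
\|v\|+h^{-1/2}\|Wv\|+\|\omega v\|\lesssim
h^{-1}\min\bigl(\|\tilde Qv\|,\ \|\omega^{-1}\tilde Qv\|\bigr).
\]
\end{lem}

\begin{proof}
First, $h\|v\|^2+\|Wv\|^2=|\im\la\tilde Qv,v\ra|$. Next let
$\vartheta=\arctan((t-t_0)/l)$, so that $\vartheta'=\omega^2$. Taylor's
formula and Schur's test give
\[
i[R,\vartheta]=h\,\omega\bigl(\Op(\partial_\tau(\chi_5r))+O(\delta)\bigr)
\omega,\qquad
\|[W,\vartheta]v\|\lesssim h\theta^{-C}l^{-1/2}\|\omega v\|,
\]
and $\|[W,\omega]v\|\lesssim\delta\theta^{-C}\|\omega v\|$. By \eqref{H},
$-\partial_\tau(\chi_5r)+Cw^2\ge c$ everywhere. Compute
$\im\la\tilde Qv,\vartheta v\ra$ and apply G\aa rding's inequality to
$\omega v$. Since $h/l\le\delta$, we find
\[
h\|\omega v\|^2\lesssim|\la\tilde Qv,\vartheta v\ra|+h\|v\|^2+\|Wv\|^2
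+h\delta\theta^{-C}\|\omega v\|^2 .
\]
The last term is absorbed. Both bounds now follow from the Cauchy--Schwarz
inequality.
\end{proof}

We record two estimates on $T_0$. Let $\varphi=\theta^{\eps_1}$ and
$L=c_1\varphi$, with $\eps_1=\eps_1(n)$ small, and let $I$ be an interval of
length $L$ in the variable $t$. Apply Proposition~\ref{cells} to $T_0f$, with
the cells which cover $\supp a_\theta$ over $I$. Since
$\|QT_0f\|\lesssim h\|f\|$, Lemma~\ref{mourre} with $l=L$ gives
$\sum\|\Op(\chi^{\Lambda_\nu})T_0f\|^2\lesssim L\|f\|^2$. Hence
\begin{equation}\label{block}
\|1_IT_0\|_{L^2\to L^q}\lesssim\theta^{\eps_1g/2}\,\cS(h)h^{-\sigma}.
\end{equation}
Next suppose that $\theta$ is not the smallest one. Cover $\supp a_\theta$ by
$O(\theta^{-C})$ cells whose angle and length are both comparable to
$\theta$, with length $c_1$ times the angle. After rescaling, $\supp a_\theta$
is at a fixed distance from the glancing set. So Lemma~\ref{nonglancing} can
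replace \eqref{loc} in the proof of \eqref{box}. With \eqref{Tquasi} we get,
for some $C_0=C_0(n)$,
\begin{equation}\label{crude}
\|T_0\|_{L^2\to L^{q_c}}\lesssim\theta^{-C_0}h^{-\sigma(q_c)}.
\end{equation}

We may also localize in $\xi$. Extend functions to $x<0$ evenly in the
Neumann case and oddly in the Dirichlet case. With $K$ large, put
\[
T=\Op(a_\theta)\,\chi(hD_x/K\theta)\,hQ^{-1}.
\]
By \eqref{Tquasi}, the extension of $v=\Op(b_1)hQ^{-1}f$ satisfies
$(hD_x)^2v=R'v+O(h\|f\|)$. Here $R'=\Op(b_2r)(|x|)$ has norm $O(\theta^2)$,
and is Lipschitz in $x$ with constant $O(\theta^{-C})$. Commuting with
$1-\chi(hD_x/K\theta)$ thus costs $O(h\theta^{-C})$, and on the support of
this multiplier $\xi^2\ge K^2\theta^2$ dominates $R'$. So
$\|(T-T_0)f\|_{H^1_h}\lesssim h\theta^{-C}\|f\|$. By \eqref{sob}, $T-T_0$ is
negligible in \eqref{piece}, \eqref{block} and \eqref{crude}.

\begin{prop}\label{disp}
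If $\eps_1$ is small, the kernel of $TT^*$ satisfies
\[
|\mathcal K(X,X')|\lesssim h^{1-n}\theta^{1/2}\delta^{d}\qquad
\text{for }X=(x,t,z),\ X'=(x',t',z'),\ |t-t'|\ge L .
\]
\end{prop}

Let us deduce \eqref{piece}. Partition the $t$ axis into intervals $I_k$ of
length $L$. The operator $\sum_{|k-k'|\le1}1_{I_k}TT^*1_{I_{k'}}$ has norm at
most $3\max_k\|1_{I_k}T\|^2$ from $L^{q'}$ to $L^q$, and \eqref{block}
applies to it. Let $\mathcal K^\sharp$ be the rest of $TT^*$. It is $O(1)$ on
$L^2$, and Proposition~\ref{disp} bounds it from $L^1$ to $L^\infty$.

If $\theta$ is not the smallest one, interpolate this last bound with the
$L^{q_c'}\to L^{q_c}$ bound which follows from \eqref{crude}:
\[
\|\mathcal K^\sharp\|_{L^{q'}\to L^q}\lesssim
h^{-2\sigma}\theta^{-2C_0+Md(1-q_c/q)}\le h^{-2\sigma}\theta .
\]
We fix $M$ so that the last inequality holds for all
$q\ge\frac12(q_c+2^*)$. For the smallest $\theta$ we have
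$\delta\sim h^{1/2}$, and we interpolate with the $L^2$ bound:
\[
\|\mathcal K^\sharp\|_{L^{q'}\to L^q}\lesssim
(h^{-n/2}\theta^{1/2})^{2\alpha}\sim
h^{-2\sigma}\theta^{\alpha-2M(1-n\alpha)}.
\]
At $q=2^*$ we have $n\alpha=1$. So we can fix $q_n\in[\frac12(q_c+2^*),2^*)$
such that the exponent of $\theta$ is positive for $q_n\le q\le2^*$. This
proves \eqref{piece}. It remains to prove Proposition~\ref{disp}.

\subsubsection{Almost conserved quantities}
The following lemma is a finite order version of the formal constructions
behind Melrose's theorem on glancing hypersurfaces \cite{Me}. Let $\cI$ be
the ideal generated by $x$ and $r_0$ in the smooth functions of $(x,y,\eta)$
near our point. Let $t_0$ be the value of $t$ at that point.

\begin{lem}\label{formal}
Let $f^0(y,\eta)$ be real with $\{r_0,f^0\}=0$. There is a real function
$F=F_0(x,y,\eta)+\xi G(x,y,\eta)$ such that
\begin{enumerate}
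\item $G=\partial_xF_0=0$ on $x=0$;
\item $F_0-f^0-f_1r_0\in\cI^2$, where $f_1(y,\eta)$ vanishes for $t=t_0$;
\item $\{p,F\}=2(\partial_xG)\,p+\cE$, with $\cE\in\cI^M$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $f(y,\eta)$ and $G$ vanishing on $x=0$, put
$F_0=f+\frac12\int_0^x\{r,G\}\,dx$. Then (1) holds, and so does the identity
in (3), with
\[
\cE=2r\,\partial_xG+(\partial_xr)G-\{r,F_0\}.
\]
Start from $f=f^0$ and $G=0$, for which $\cE\in\cI$. Suppose that
$\cE\in\cI^k$. Modulo $\cI^{k+1}$, it is a combination of the monomials
$x^ir_0^{k-i}$ with coefficients depending on $(y,\eta)$. Since
$\{r,r_0\}=x\{\kappa_0,r_0\}+O(x^2)$, the operator $\{r,\cdot\}$ preserves
$\cI^k$. Hence adding $g_ix^ir_0^{k-i}$ to $G$, with $1\le i\le k$, changes
$\cE$ modulo $\cI^{k+1}$ by
\[
g_i\bigl((2i+1)\kappa_0x^ir_0^{k-i}+2i\,x^{i-1}r_0^{k-i+1}\bigr).
\]
Adding $f_kr_0^k$ to $f$ changes it by
$-\{r_0,f_k\}r_0^k-kf_k\{\kappa_0,r_0\}\,xr_0^{k-1}$. As $\kappa_0\ne0$, we
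can remove the monomials with $i=k,\dots,1$ in turn. The coefficient $g_1$ is
then an affine function of $f_k$. The vanishing of the coefficient of $r_0^k$
becomes a linear differential equation for $f_k$ along $d/dt$. We solve it
with $f_k=0$ at $t=t_0$, and obtain $\cE\in\cI^{k+1}$.
\end{proof}

Apply the lemma to the $2d$ first integrals $\mathbf f$ of $d/dt$ which equal
$(z,\zeta)$ at $t=t_0$, and to $r_0$. Denote the resulting $\R^{2d+1}$-valued
function by $\mathbf F$. It depends on $\xi$ only through $x\xi$. Its last
component equals $\jmath\,r_0$ on $x=0$, where $\jmath$ is as close to $1$ as
we wish if $V$ is small.

For each component $F$, cut off $F_0$ and $G$ away from our region, keeping
(1), and write $F$ also for the operator $\Op(F_0)+\Op(G)hD_x$. By (1), it
preserves both boundary conditions on smooth functions, and it can be
integrated by parts with no boundary term. By (1) and (2), the Hamilton field
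of $F$ sends $x$ and $r_0$ to polynomials in $\xi$ with coefficients in
$\cI$. Therefore $\{F,w\}$ and $\{F,\{F,w\}\}$ are polynomials in $\xi$ whose
coefficients are bounded uniformly in $\theta$.

\subsubsection{Propagation of wave packets}
We have $Tf(X)=\la f,\Phi_X\ra$ with $\Phi_X=h(Q^*)^{-1}\psi_X$. Here
$\psi_X$ is the restriction to the half-space of the sum or difference of
\[
\tilde X\longmapsto(2\pi h)^{-n}\int e^{i(\tilde X-X)\cdot(\xi,\eta)/h}
a_\theta(X,\eta)\chi(\xi/K\theta)\,d\xi\,d\eta
\]
and its reflection. Thus $\mathcal K(X,X')=\la\Phi_{X'},\Phi_X\ra$. Decompose
the integral smoothly into boxes with centers $\Xi_\nu$, of side
$\varrho=\delta/\theta$ in $\xi$ and $\delta$ in $\eta$. This gives
$\psi_X=\sum\psi_\nu$ and $\Phi_X=\sum\Phi_\nu$. Put
\[
\fm^2=h^{1-n}\varrho\,\delta^d,\qquad p_\nu=p(X,\Xi_\nu),\qquad
\mathbf F_\nu=\mathbf F(X,\Xi_\nu).
\]
Primed letters refer to $X'$.

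\begin{lem}\label{packets}
We have $\|\Phi_\nu\|\lesssim\fm\la p_\nu/\delta\ra^{-1}$ and, for every $k$,
\[
|\la\Phi'_{\nu'},\Phi_\nu\ra|\lesssim_k\fm^2
\la(\mathbf F_\nu-\mathbf F'_{\nu'})/\delta\ra^{-k}.
\]
\end{lem}

\begin{proof}
Call \emph{packet} a function on the half-space of the form
\[
h^{-n}\varrho\,\delta^{n-1}e^{i(\tilde X-X)\cdot\Xi/h}\,
\phi\bigl((\tilde x-x)\varrho/h,(\tilde y-y)\delta/h\bigr),
\]
where $\phi$ has bounded Schwartz seminorms on its domain. Then $\psi_\nu$ is
a packet with $\Xi=\Xi_\nu$, plus $O(\la x\varrho/h\ra^{-\infty})$ times a
packet with the reflected frequency. Let $\omega$ be the weight of
Lemma~\ref{mourre}, centered at the coordinate $t$ of $X$, with $l=h/\delta$.
A packet $\psi$ satisfies $\|\omega^{-1}\psi\|\lesssim\fm$ and
$\|(hD_x)^i\psi\|\lesssim(\delta/h)^{1/2}\fm$.

The spatial widths of a packet are at most $\delta$. Moreover
$|\xi|\lesssim\theta$ and $x\lesssim\theta^2$. So $p$ and $F$ vary by
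$O(\delta)$ across a packet. Reflecting the frequency does not change $p$,
and changes $F$ by $O(x\theta)=O(\delta\la x\varrho/h\ra)$. Finally $w$
vanishes within $c\theta^2$ of the center. It follows that
$(Q^*-p_\nu)\psi_\nu=\delta\tilde\psi$ with
$\|\omega^{-1}\tilde\psi\|\lesssim\fm$, and that $(F-F_\nu)^k\psi_\nu$ is
$\delta^k$ times a sum of two packets.

Lemma~\ref{mourre} gives $\|\Phi_\nu\|\lesssim\fm$. Also
\[
p_\nu\Phi_\nu=h\psi_\nu-\delta\,h(Q^*)^{-1}\tilde\psi ,
\]
and $(h\delta)^{1/2}\le\delta$. This proves the first assertion.

For the second, write $v=O(s)$ if $\|(hD_x)^iv\|\lesssim_is$ for all $i$. Say
that an operator is $O(s)$ if it maps $O(1)$ to $O(s)$. Let
$v_k=(F-F_\nu)^k\Phi_\nu$, which lies in the domain of $P$. We prove by
induction on $k$ that
\begin{equation}\label{moments}
v_k=O(\delta^k\fm),\qquad Wv_k=O(h^{1/2}\delta^k\fm),\qquad
Q^*v_k=O(h^{1/2}\delta^k\fm).
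\end{equation}
We start from
\begin{equation}\label{leibniz}
Q^*v_k=h(F-F_\nu)^k\psi_\nu-\sum_{i=1}^k\binom ki
\operatorname{ad}_F^i(Q^*)\,v_{k-i},
\end{equation}
and claim that the sum is $O(h\delta^k\fm)$. For $i\ge3$, the calculus gives
$\operatorname{ad}_F^i(Q^*)=O(h^i\theta^{-2i})=O(h\delta^i)$. For $i=2$, the
bounds on the brackets of $F$ with $w$ give
$\operatorname{ad}_F^2(Q^*)=O(h^2)=O(h\delta^2)$. For $i=1$ we have
\begin{gather*}
[F,P]=ih\bigl(2\Op(\partial_xG)P+\Op(\cE_0)+\Op(\cE_1)hD_x\bigr)+O(h^2),\\
[F,W^2]=2[F,W]W+O(h^2\theta^{-C}),\qquad[F,W]=O(h).
\end{gather*}
Here $\cE_0$ and $\cE_1$ are fixed symbols which, by Lemma~\ref{formal},
belong to $\cI^M$ near $\supp b_3$. Hence $\Op(\cE_0)(1-W)$ and
$\Op(\cE_1)hD_x(1-W)$ are $O(\delta)$. Since $P=Q^*-i(h+W^2)$, we obtain
\[
[F,Q^*]=O(h\delta)+O(h)W+O(h)Q^* .
\]
The claim follows from \eqref{moments} for lower indices and
$h^{1/2}\le\delta$.

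Now \eqref{leibniz} gives the third bound in \eqref{moments}. Write $v_k$ as
the sum of the images under $(Q^*)^{-1}$ of the two terms of \eqref{leibniz}.
Apply the weighted form of Lemma~\ref{mourre} to the first and the unweighted
form to the second. This gives the $L^2$ bounds for $v_k$ and $Wv_k$. Their
$x$-derivatives are then bounded using
$(hD_x)^2=Q^*+R-i(h+W^2)$ and $[Q^*,W]=O(h\theta^{-C})$. This proves
\eqref{moments}.

The formal adjoint of $F$ is $F+O(h)$, and each commutator with $F$ gains a
factor $h\le\delta$. So also
$(F^*-F'_{\nu'})^k\Phi'_{\nu'}=O(\delta^k\fm)$. Write
$F'_{\nu'}-F_\nu=(F-F_\nu)-(F-F'_{\nu'})$, expand the $k$-th power, and
integrate by parts. We get
\[
|F'_{\nu'}-F_\nu|^k\,|\la\Phi'_{\nu'},\Phi_\nu\ra|\lesssim\delta^k\fm^2
\]
for each component $F$, as required.
\end{proof}

\subsubsection{Proof of Proposition~\ref{disp}}
Let $\eps>0$ be small. There are $O(\delta^{-C})$ pairs $(\nu,\nu')$. By
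Lemma~\ref{packets}, those with
$|\mathbf F_\nu-\mathbf F'_{\nu'}|\ge\delta^{1-\eps}$ are negligible. For the
others we use the first bound of that lemma. Since $p$ and $\mathbf F$ vary
by $O(\delta)$ on a box, we can replace the sum by an integral:
\begin{equation}\label{count}
|\mathcal K(X,X')|\lesssim\frac{\fm^2}{(\varrho\,\delta^{d+1})^2}\,\mathcal J
+O(\delta^\infty)\fm^2,\qquad
\mathcal J=\int_{|\mathbf F-\mathbf F'|\lesssim\delta^{1-\eps}}
\frac{d\xi\,d\eta\,d\xi'\,d\eta'}{\la p/\delta\ra\la p'/\delta\ra}.
\end{equation}
Here $p$, $\mathbf F$ are evaluated at $(X,\xi,\eta)$, and $p'$, $\mathbf F'$
at $(X',\xi',\eta')$. On the domain of integration
$|\xi|,|\xi'|\lesssim\theta$ and $|r_0|,|r_0'|\lesssim\theta^2$.

Regard $x\xi$ and $x'\xi'$ as parameters, and consider the map
\[
(\eta,\eta')\longmapsto\bigl(\mathbf F-\mathbf F',\ r(X,\eta)\bigr)
\in\R^{2d+2}.
\]
Every point of the domain is within $O(\theta^2)$ of a configuration in which
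$x=x'=0$, and $(y,\eta)$, $(y',\eta')$ are the points with times $t$, $t'$ on
one integral curve of $d/dt$ in $\cG$. At such a configuration, use
$(\zeta,r_0)$ and $(\zeta',r_0')$ as coordinates. The differential of the map
is then block triangular. Its last two components have differentials
$\jmath\,dr_0-\jmath'\,dr_0'$ and $dr_0$. The remaining diagonal block is
\[
\bigl[\,\partial_\zeta\mathbf f(y,\zeta),\
-\partial_{\zeta'}\mathbf f(y',\zeta')\,\bigr].
\]
Compose it with the differential of the flow from time $t_0$ to time $t'$.
We see that the norm of its inverse is controlled by that of the inverse of
$\partial z(t')/\partial\zeta(t)$. By \eqref{H}, this last matrix is $t'-t$
times a small perturbation of a fixed definite matrix, if $V$ is small. So
the inverse of the differential is $O(L^{-1})$.

For small $\eps_1$ we have $\theta\ll L^C$. By the inverse function theorem,
we can cover the domain by $O(L^{-C})$ sets on which the map has a smooth
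inverse. Each inverse is defined on a ball of radius $\gtrsim L^C$, in the
parameters as well, and its derivatives of order at most two are $O(L^{-C})$.
On one such set, use $(\mathbf F-\mathbf F',p)$ as variables in place of
$(\eta,\eta')$. Then
\[
p'=\xi'^2-\Gamma\bigl(\mathbf F-\mathbf F',\ \xi^2-p,\ x\xi,\ x'\xi'\bigr),
\]
where the derivative of $\Gamma$ in its second argument is
$\jmath/\jmath'+O(\theta^2L^{-C})$. So, for fixed $\mathbf F-\mathbf F'$ and
$p$, the Hessian of $p'$ on the disc $|(\xi,\xi')|\lesssim\theta$ is close to
$\operatorname{diag}(-2,2)$.

It follows that $\{|p'|\le s\}$ has area $O(s\log\frac1s)$ for small $s$.
Indeed, $\nabla p'$ is bi-Lipschitz, so the set where
$|\nabla p'|\le s^{1/2}$ has area $O(s)$. Each dyadic region
$|\nabla p'|\sim\gamma\ge s^{1/2}$ has diameter $O(\gamma)$, and contributes
$O(\gamma\cdot s/\gamma)$. Consequently
$\iint\la p'/\delta\ra^{-1}d\xi\,d\xi'\lesssim\delta\log^2\frac1\delta$.
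Integrating next in $p$ and in $\mathbf F-\mathbf F'$, we obtain
\[
\mathcal J\lesssim L^{-C}\,\delta^{(2d+1)(1-\eps)}\,\delta^2
\log^3\tfrac1\delta .
\]
Insert this in \eqref{count} and recall that $\delta/\varrho=\theta$:
\[
|\mathcal K(X,X')|\lesssim h^{1-n}\,\theta\,\delta^d\,L^{-C}
\delta^{-(2d+2)\eps}.
\]
For $\eps_1$ and $\eps$ small, this is Proposition~\ref{disp}. \qed

\smallskip
Gliding points are therefore regular, so $\Sigma\subset\cG_1$, and $\Sigma$
is empty. Hence $\cS$ is bounded. This proves \eqref{goal} and
Theorem~\ref{th2}.

\begin{thebibliography}{99}
\bibitem{BG} H. Bahouri, P. G\'erard, High frequency approximation of
solutions to critical nonlinear wave equations, \emph{Amer. J. Math.} 121
(1999).
\bibitem{BS} H. Bahouri, J. Shatah, Decay estimates for the critical
semilinear wave equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire} 15 (1998).
\bibitem{BeGo} M. Beceanu, M. Goldberg, Strichartz estimates and maximal
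operators for the wave equation in $\R^3$, \emph{J. Funct. Anal.} 266 (2014).
\bibitem{BSS} M. Blair, H. Smith, C. Sogge, Strichartz estimates for the wave
equation on manifolds with boundary, \emph{Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire} 26 (2009).
\bibitem{Bo} J. Bourgain, Global wellposedness of defocusing critical
nonlinear Schr\"odinger equation in the radial case, \emph{J. Amer. Math.
Soc.} 12 (1999).
\bibitem{BD} J. Bourgain, C. Demeter, The proof of the $l^2$ decoupling
conjecture, \emph{Ann. of Math.} 182 (2015).
\bibitem{BLP} N. Burq, G. Lebeau, F. Planchon, Global existence for energy
critical waves in 3-D domains, \emph{J. Amer. Math. Soc.} 21 (2008).
\bibitem{BP} N. Burq, F. Planchon, Global existence for energy critical waves
in 3-d domains: Neumann boundary conditions, \emph{Amer. J. Math.} 131
(2009).
\bibitem{CK} M. Christ, A. Kiselev, Maximal functions associated to
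filtrations, \emph{J. Funct. Anal.} 179 (2001).
\bibitem{GL} P. G\'erard, \'E. Leichtnam, Ergodic properties of
eigenfunctions for the Dirichlet problem, \emph{Duke Math. J.} 71 (1993).
\bibitem{Gr} M. Grillakis, Regularity and asymptotic behaviour of the wave
equation with a critical nonlinearity, \emph{Ann. of Math.} 132 (1990).
\bibitem{ILLP} O. Ivanovici, R. Lascar, G. Lebeau, F. Planchon, Dispersion
for the wave equation inside strictly convex domains II: the general case,
\emph{Ann. PDE} 9 (2023).
\bibitem{IS} O. Ivanovici, D. S\'anchez Sanz, Dispersion for the wave
equation with Neumann boundary condition inside general strictly convex
domains, arXiv:2609.40114.
\bibitem{KSZ} V. Kalantarov, A. Savostianov, S. Zelik, Attractors for damped
quintic wave equations in bounded domains, \emph{Ann. Henri Poincar\'e} 17
(2016).
\bibitem{KTZ} H. Koch, D. Tataru, M. Zworski, Semiclassical $L^p$ estimates,
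\emph{Ann. Henri Poincar\'e} 8 (2007).
\bibitem{LL} D. Lafontaine, C. Laurent, On scattering and profile
decomposition for critical nonlinear waves outside weakly trapping obstacles,
arXiv:2604.15947.
\bibitem{Me} R. Melrose, Equivalence of glancing hypersurfaces,
\emph{Invent. Math.} 37 (1976).
\bibitem{MS} R. Melrose, J. Sj\"ostrand, Singularities of boundary value
problems I, \emph{Comm. Pure Appl. Math.} 31 (1978).
\bibitem{Mo} E. Mourre, Absence of singular continuous spectrum for certain
self-adjoint operators, \emph{Comm. Math. Phys.} 78 (1981).
\bibitem{Na} K. Nakanishi, Scattering theory for the nonlinear Klein--Gordon
equation with Sobolev critical power, \emph{Int. Math. Res. Not.} (1999).
\bibitem{ShSt} J. Shatah, M. Struwe, Well-posedness in the energy space for
semilinear wave equations with critical growth, \emph{Int. Math. Res. Not.}
(1994).
\bibitem{SS95} H. Smith, C. Sogge, On the critical semilinear wave equation
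outside convex obstacles, \emph{J. Amer. Math. Soc.} 8 (1995).
\bibitem{SS07} H. Smith, C. Sogge, On the $L^p$ norm of spectral clusters for
compact manifolds with boundary, \emph{Acta Math.} 198 (2007).
\bibitem{St} M. Struwe, Globally regular solutions to the $u^5$
Klein--Gordon equation, \emph{Ann. Scuola Norm. Sup. Pisa} 15 (1988).
\bibitem{Tao} T. Tao, Spacetime bounds for the energy-critical nonlinear wave
equation in three spatial dimensions, \emph{Dyn. Partial Differ. Equ.} 3
(2006).
\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc.,
2012.
\end{thebibliography}
\end{document}
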